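\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\def\Br{{\rm Br}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Aut{{\rm Aut}}
\def\tr{{\rm tr}}
\def\rad{{\rm rad}}
\def\sm{{\rm sm}}
\def\sF{{\cal F}}
\def\sC{{\cal C}}
\def\sY{{\cal Y}}
\def\sZ{{\cal Z}}
\def\T{{\cal T}}
\def\bi{{\bf i}}
\def\bj{{\bf j}}
\def\et{{\rm{\acute et}}}

\title{Universality of word varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $k$ be a number field and let $\alpha\neq I$ be an element of $\SL(2)(k)$.
We prove that the $k$-points of any affine variety defined over $\Q$ can be read off from the
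solutions of one matrix equation $w(X_1,\ldots,X_r)=\alpha$, for a suitable word $w$.
Hence such equations can violate the Hasse principle with no \'etale Brauer--Manin obstruction,
and deciding their solubility is equivalent to Hilbert's tenth problem over $k$.
Granting the $abc$ inequality, a proof of which has recently been announced, we also determine
the images of word maps on $\SL(2)(k)$. Up to $O(X^\varepsilon)$ traces of height at most $X$,
they are exactly the Diophantine sets invariant under automorphisms.
\end{abstract}

\section*{Introduction}

Let $k$ be a number field and let $w$ be an element of the free group $\sF_r$ on $r$ letters.
The {\em word variety} $S_{w,\alpha}$ is the fibre of the word map $w\colon\SL(2)^r\to\SL(2)$
over a matrix $\alpha\in\SL(2)(k)$. The geometry of word maps is surveyed in \cite{GKP}, and
local-global questions about their fibres are discussed in \cite{Ku}.
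Our aim is to find out what the sets $S_{w,\alpha}(k)$ can be, and how their
non-emptiness can depend on $\alpha$.

The best understood word is the commutator. By a theorem of Thompson \cite{Th}, it takes every
non-central value. Bandman, Kunyavski\u\i, and Skorobogatov \cite{BKS} described word varieties
in two letters by means of conic bundles over trace surfaces. For non-central semisimple $\alpha$
they deduced that the commutator variety is $k$-unirational, though not always $k$-rational, and that
weak approximation on its smooth proper models is controlled by the Brauer group.
The failures of the Hasse principle for commutators in $\SL(2)(\Z[1/p])$ found in \cite{GMS}
also come from a reciprocity law.

We show that for general words the arithmetic of $S_{w,\alpha}$ is as complicated as that of an
arbitrary variety. Fix any $\alpha\neq I$. To every closed subvariety $Y\subset\A^l$ defined over $\Q$
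we attach a word $w$ and a morphism $\pi\colon S_{w,\alpha}\to\A^l_k$ such that
$$\pi\big(S_{w,\alpha}(k)\big)=Y(k),$$
and such that $\pi$ has sections Zariski locally on $Y$, see Theorem \ref{fibres}.
It follows that the equation $w=\alpha$ can be insoluble in $\SL(2)(k)$ while having adelic solutions
that survive the \'etale Brauer--Manin obstruction, see Corollary \ref{BM}.
It also follows that deciding whether $\alpha$ is a value of a given word is equivalent to
Hilbert's tenth problem over $k$, see Corollary \ref{H10}.

Our second result concerns all $\alpha$ at once. Lubotzky \cite{Lub} proved that a subset of a
non-abelian finite simple group is the image of a word map if and only if it contains the identity and is
invariant under automorphisms. We prove an analogue for $\SL(2)(k)$, assuming the $abc$ inequality
over $k$. For every $\varepsilon>0$ there is a set $\Theta\subset k$, with $O(X^\varepsilon)$ elements of
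height at most $X$, that has the following property. A subset of $\SL(2)(k)$ containing all matrices with trace in $\Theta$
is the image of a word map if and only if it is Diophantine and invariant under $\GL(2)(k)$ and $\Aut(k)$,
see Theorem \ref{images}. An error term of this kind is unavoidable, see Remark \ref{sharp}.
The words in both theorems have many letters, but the Hasse principle fails already
for words in two letters, see Proposition \ref{two}.

A negative solution of Hilbert's tenth problem over $\Q$ was announced in \cite{OAI}.
The preprint \cite[Theorem A]{NF} asserts that $\Z$ is Diophantine in every number field, and
uses a proof of the $abc$ inequality over number fields announced by OpenAI.
Together with these results, our theorems produce a single word whose set of values
in $\SL(2)(\Q)$ is not recursive. They also produce a word whose values are exactly the matrices with trace
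a prime number or an element of $\Theta$. We do not examine the proofs of these recent results,
and state them as hypotheses wherever they are needed.
Theorem \ref{fibres} and Corollaries \ref{H10} and \ref{BM} do not depend on them.

For {\em systems} of equations with constants in Chevalley groups of rank at least 2, the equivalence with
Hilbert's tenth problem is known \cite{MS,BMP}. The idea of recovering the ground ring from a root
subgroup, which we also use, goes back to Mal'cev. Single equations of the form $w=\alpha$ are undecidable
in some free nilpotent groups \cite{Rom}, whereas in $\SL(2)(\Z)$ all systems are decidable \cite{DG}.
Our main difficulty is that the equation $w=\alpha$ imposes only one condition on a conjugacy
class of $r$-tuples, namely $\tr(w)=\tr(\alpha)$, and we need it to imply arbitrarily many.

We overcome this by using words in $x$ and $yxy^{-1}$. The trace of such a word depends only on
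$\tr(x)$ and $\tr(xyx^{-1}y^{-1})$, a feature exploited for Engel words in \cite{BGG}.
So the trace surface of \cite{BKS} is fibred over a plane curve. When this curve has genus at
least 2, Faltings's theorem turns one condition on rational solutions into two.
An argument at one prime removes the unwanted rational points of the curve. This gives
a word $g(x,y)$ such that $g(A,B)=\alpha$ forces $A=\alpha$ together with a condition on $B$,
and such a word can be substituted into itself any number of times.
The $abc$ inequality shows that one word $g$ works for almost all $\alpha$.

\section{Preliminaries}

Throughout, $k$ is a field of characteristic zero and $[x,y]=xyx^{-1}y^{-1}$. We write
$$E(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad E'(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},
\qquad N(y)=\begin{pmatrix}0&y\\-y^{-1}&0\end{pmatrix}.$$
Every element of $\SL(2)(k)$ has the form $E(y_1)E'(y_2)E(y_3)E'(y_4)$ with $y_i\in k$.
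Two non-central elements of $\SL(2)(k)$ with the same trace are conjugate under $\GL(2)(k)$.

\subsection{Trace identities}

Define $U_n\in\Z[s]$, $n\in\Z$, by
$U_n(\lambda+\lambda^{-1})=(\lambda^n-\lambda^{-n})/(\lambda-\lambda^{-1})$.
For $n\geq1$ this polynomial is monic with $n-1$ simple roots, and is coprime to $U_{n+1}$.
If $A\in\SL(2)(k)$ has trace $s$, then
\begin{equation}
A^n=U_n(s)A-U_{n-1}(s)I. \label{CH}
\end{equation}
For $A,B\in\SL(2)(k)$ put
$$\delta(A,B)=\tr([A,B])-2=-\det(AB-BA).$$
This vanishes exactly when $A$ and $B$ have a common eigenvector over $\bar k$, see
\cite[Proposition 2.1]{BKS}. We shall use the polynomials
$$\Phi_n(s,d)=U_n(d+2)^2\,d\,(d+4-s^2),\qquad R(s,d)=s^2d^3(d+4-s^2)(d+3-s^2)^2,$$
and the word
$$\kappa(x,y)=[xx'^{-1},x^{-1}x'],\quad\text{where}\quad x'=yxy^{-1}.$$
Note that $\Phi_n$ is monic in $d$ for $n\geq 1$.

\begin{lem} \label{traces}
Let $A,B\in\SL(2)(k)$, $s=\tr(A)$, $d=\delta(A,B)$, and $A'=BAB^{-1}$. For all integers $m,n$ we have:

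{\rm (i)} $\delta(A^m,B^n)=U_m(s)^2\,U_n(\tr(B))^2\,d$;

{\rm (ii)} $\tr(A^mBA^nB^{-1})=\tr(A^{m+n})-U_m(s)U_n(s)\,d$;

{\rm (iii)} $\delta(A,A')=d(d+4-s^2)$ and $\delta(A,[A,B]^n)=\Phi_n(s,d)$;

{\rm (iv)} $\delta(A,\kappa(A,B))=R(s,d)$, and $\kappa(A,B)=I$ if $d=0$.
\end{lem}
{\em Proof.} Part (i) follows from (\ref{CH}) and the determinant formula for $\delta$.
Since $\tr(AA'^{-1})=d+2$, we have $\tr(AA')=s^2-2-d$, so $\tr(A(A'-A))=-d$.
Part (ii) now follows from (\ref{CH}), because $A'^n-A^n=U_n(s)(A'-A)$ has trace zero.

Write $A=s/2+\bi+\bj$ and $A'=s/2+\bi-\bj$ with $\bi,\bj$ of trace zero. A matrix $M$ of trace zero
satisfies $M^2=-\det(M)$. Hence $(\bi\pm\bj)^2=(s^2-4)/4$ and $(A-A')^2=d$, that is,
$$\bi\bj=-\bj\bi,\qquad 4\bj^2=d,\qquad 4\bi^2=s^2-4-d.$$
We have $AA'-A'A=-4\bi\bj$, so $\delta(A,A')=16(\bi\bj)^2=d(d+4-s^2)$.
As $[A,B]=AA'^{-1}$ and $\delta(A,AC)=\delta(A,C)$ for all $C$, the rest of (iii) follows from (i).

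Put $C=AA'^{-1}=1+d/2+s\bj+2\bi\bj$ and $C'=A^{-1}A'=1+d/2-s\bj+2\bi\bj$. Multiplying out, we find
$$CC'-C'C=-2sd\,\bi,\qquad (C'C)^{-1}=1-2d\,\bi^2-sd\,\bi-(2d+4)\bi\bj.$$
Thus $K=\kappa(A,B)$ equals $I-2sd\,\bi\,(C'C)^{-1}$, and
$AK-KA=4sd(1+4\bi^2)\bi\bj$. Squaring the last matrix gives (iv). \hfill $\Box$

\subsection{Zariski dense pairs}

Let
$$\omega(p,q)=\big[[p^{120},q^{120}],[p^{120},q^{-120}]\big],\qquad \Omega=\omega(E(1),E'(-1)).$$
The matrices $E(120)$ and $E'(-120)$ generate a free group of rank 2, so $\Omega$ has infinite order.

\begin{lem} \label{dense}
Let $P,Q\in\SL(2)(k)$ satisfy $\omega(P,Q)\neq I$. Then $P^{120}\neq I$, and the group
$\langle P,Q\rangle$ is Zariski dense in $\SL(2)$.
\end{lem}
{\em Proof.} The first claim is clear. Over $\bar k$, a proper closed subgroup of $\SL(2)$ lies in a Borel subgroup,
or lies in the normaliser of a maximal torus, or is finite of exponent dividing 120. In each case the 120th powers
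of its elements lie in one Borel subgroup. This is metabelian, so $\omega$ vanishes. \hfill $\Box$

\begin{lem} \label{product}
There is an integer $L$, independent of $k$, such that every $\alpha\in\SL(2)(k)$ can be written as
$$\alpha=\prod_{i=1}^L\big(C_{2i-1}\Omega C_{2i-1}^{-1}\big)\big(C_{2i}\Omega^{-1}C_{2i}^{-1}\big),
\qquad C_j\in\SL(2)(k).$$
If $\alpha$ is non-central, the $C_j$ can be chosen so that the trace of the product has non-zero
differential with respect to $C_{2L-1}$.
\end{lem}
{\em Proof.} Let $\sC$ be the set of matrices $C\Omega C^{-1}C'\Omega^{-1}C'^{-1}$ with $C,C'\in\SL(2)(k)$.
It contains $I$ and is stable under inversion and under conjugation by $\SL(2)(k)$.
For $k=\Q$ it generates a non-central normal subgroup, which must be $\SL(2)(\Q)$.
So $E(1)\in\sC^{L_0}$ for some $L_0$ independent of $k$. Then $E(\pm b^2)\in\sC^{L_0}$ for all $b\in k$.
Every $y\in k$ is a difference of two squares, so $E(y)$ and $E'(y)$ lie in $\sC^{2L_0}$.
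Hence $\SL(2)(k)=\sC^{8L_0}$.

Put $L=8L_0+1$ and take $C_{2L-1}=C_{2L}=C$. If $\alpha$ is non-central, choose $C$ so that
$\gamma=C\Omega C^{-1}$ does not commute with $\alpha$. This is possible because the conjugates of $\Omega$ generate $\SL(2)(k)$.
Replacing $C_{2L-1}$ by $(I+\epsilon M)C$, where $\epsilon^2=0$ and $\tr(M)=0$, changes the trace of the product
by $\epsilon\,\tr(M(\alpha-\gamma^{-1}\alpha\gamma))$. This is non-zero for some $M$. \hfill $\Box$

\begin{lem} \label{test}
Let $\Phi\in\Z[s,d]$ be monic in $d$. There is a finite set $\sZ$ of words in $p,q$ with the following
property. If $P,Q\in\SL(2)(k)$ generate a Zariski dense subgroup and $A,B\in\SL(2)(k)$ are non-central,
then for some $z\in\sZ$
\begin{equation}
\Phi\Big(\tr(A),\,\delta\big(A,\,z(P,Q)\,B\,z(P,Q)^{-1}\big)\Big)\neq0. \label{fz}
\end{equation}
\end{lem}
{\em Proof.} For each word $z$ the left side of (\ref{fz}) is a regular function $f_z$ on $\SL(2)^4_\Q$.
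The ideal generated by all the $f_z$ is generated by those with $z$ in a finite set $\sZ$.
Suppose that these vanish at $(A,B,P,Q)$. Then all $f_z$ vanish there. By density, the function
$C\mapsto\delta(A,CBC^{-1})$ takes finitely many values on $\SL(2)(\bar k)$, so it is constant.
However, each of $A$ and $B$ has one or two eigenlines. Hence some conjugate of $B$ shares an eigenline with $A$
and some other conjugate does not, a contradiction. \hfill $\Box$

\subsection{Heights}

Let $k$ be a number field with absolute logarithmic height $h$. By the height of $x\in k$ we mean
$\exp h(x)$. There are $O(X^{2[k:\Q]})$ elements of $k$ of height at most $X$.
For $x\in k^\times$ put
$$\rad(x)=\frac{1}{[k:\Q]}\sum_{v_{\mathfrak p}(x)>0}\log {\rm N}{\mathfrak p},$$
so that $\rad(x)\leq h(x)$. The {\em $abc$ inequality over $k$} says that for every $\varepsilon>0$
$$(1-\varepsilon)h(x)\leq\rad(x)+\rad(1-x)+\rad(1/x)+O_\varepsilon(1),\qquad x\in k\setminus\{0,1\}.$$
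It will be used only through the next lemma.

\begin{lem} \label{abc}
Assume the $abc$ inequality over $k$. Let $n\geq 6$ and let $\Psi\in\Z[s,d]$ be divisible by $U_n(s)U_n(d+2)$.
For all $s,d\in k$ with $\Psi(s,d)\neq0$ we have
$$(n-5)\max\{h(s),h(d)\}\leq h(\Psi(s,d))+O(1).$$
\end{lem}
{\em Proof.} We first recall an argument of Elkies \cite{El}. Let $f\in\Z[x]$ be monic without multiple roots.
Belyi's theorem \cite{Bel} gives a map $\beta\in\Q(x)$, of degree $D$ say, which is unramified outside
$\{0,1,\infty\}$ and sends the roots of $f$ into this set. The preimage of $\{0,1,\infty\}$ has $D+2$ geometric points.
Apply the $abc$ inequality to $\beta(x)$ with $\varepsilon=1/D$. Apart from a fixed finite set,
a prime contributes to the right side only if $x$ reduces to one of these $D+2$ points.
The points that are not roots of $f$ contribute at most $(D+2-\deg f)h(x)+O(1)$.
Since $h(\beta(x))=Dh(x)+O(1)$, we obtain
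$$(\deg f-3)h(x)\leq\rad(f(x))+O(1)\quad\text{whenever}\quad f(x)\neq0.$$

If $v_{\mathfrak p}(U_n(s))>0$, then $s$ is integral at $\mathfrak p$, so
$v_{\mathfrak p}(d)<0$ or $v_{\mathfrak p}(\Psi(s,d))>0$. Therefore
$$(n-4)h(s)\leq\rad(U_n(s))+O(1)\leq h(d)+h(\Psi(s,d))+O(1).$$
Using $U_n(d+2)$ we get the same inequality with $h(s)$ and $h(d)$ exchanged. \hfill $\Box$

\section{Replacing several equations by one}

\subsection{The word $g$ and its exceptional traces} \label{S2.1}

Fix integers $m,n\geq1$ and define
$$g(x,y)=x^{m+1}\,v\,x^{-m}\,v^{-1},\quad\text{where}\quad v=\kappa\big(x,[x,y]^n\big).$$
Let $s=\tr(A)$ and $d=\delta(A,B)$. By Lemma \ref{traces},
\begin{equation}
\tr(g(A,B))=s+\Psi(s,d),\qquad \Psi(s,d)=U_m(s)U_{m+1}(s)\,R\big(s,\Phi_n(s,d)\big). \label{trg}
\end{equation}
If $\Phi_n(s,d)=0$, then $v(A,B)=I$ by Lemma \ref{traces} (iv), so $g(A,B)=A$.
This applies, in particular, when $A$ and $B$ commute. We call
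$$\Theta_{m,n}=\{s+\Psi(s,d)\ :\ s,d\in k,\ \Phi_n(s,d)\neq0\}$$
the set of {\em exceptional traces}. By definition, for $A,B\in\SL(2)(k)$ we have
\begin{equation}
\tr(g(A,B))\notin\Theta_{m,n}\ \Longrightarrow\ g(A,B)=A\ \text{ and }\ \Phi_n(\tr(A),\delta(A,B))=0.
\label{key}
\end{equation}
From now on $\sZ$ is the set given by Lemma \ref{test} for $\Phi=(d+4)\Phi_n$.
When a point of $\SL(2)^r$ is fixed, we denote a word and its value by the same symbol.

\begin{prop} \label{one}
Let $w_0,\rho_1,\ldots,\rho_e\in\sF_r$, and let $p,q$ be two of the letters.
One can compute a word $w\in\sF_r$ with the following properties at every point of $\SL(2)(k)^r$.

{\rm (i)} If $w_0$ is central, then $w=w_0$.

{\rm (ii)} If all $\rho_i$ are central, then $w=w_0$, and the functions $\tr(w)$ and $\tr(w_0)$
have the same differential.

{\rm (iii)} If $\tr(w)\notin\Theta_{m,n}$, then $w=w_0$. If, in addition, $w$ is non-central and
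$\langle p,q\rangle$ is Zariski dense, then all $\rho_i$ are central.
\end{prop}
{\em Proof.} List the words $z\rho_iz^{-1}$, where $z\in\sZ$ and $1\leq i\leq e$, as $v_1,\ldots,v_J$.
Put $w_j=g(w_{j-1},v_j)$ and $w=w_J$.

In cases (i) and (ii) we see by induction that $w_{j-1}$ commutes with $v_j$, so $w_j=w_0$ for all $j$.
Since $d$ divides $\Psi(s,d)$, the function $\tr(w_j)-\tr(w_{j-1})$ is a multiple of
$\det(w_{j-1}v_j-v_jw_{j-1})$. This determinant vanishes to order at least 2 at a point where
$w_{j-1}$ and $v_j$ commute. This proves (i) and (ii).

In case (iii), descending induction using (\ref{key}) shows that $w=w_j$ and
$\Phi_n(\tr(w),\delta(w,v_j))=0$ for all $j$. It remains to apply Lemma \ref{test} with $A=w$ and $B=\rho_i$.
\hfill $\Box$

\subsection{The size of the exceptional set}

In this subsection $k$ is a number field.

\begin{lem} \label{padic}
Given finitely many pairs $(s_i,e_i)\in k\times k^\times$, there is an $n\geq1$ such that
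$\Phi_n(s_i,d)\neq e_i$ for all $i$ and all $d\in k$.
\end{lem}
{\em Proof.} Choose a prime $\mathfrak p$ at which all $s_i$ are integral and all $e_i$ are units.
Let $\mathbb F$ be its residue field and let $n$ be the order of $\SL(2)(\mathbb F)$.
Applying (\ref{CH}) to companion matrices, we see that $U_n$ vanishes at every element of $\mathbb F$.
So $v_{\mathfrak p}(\Phi_n(s_i,d))>0$ when $v_{\mathfrak p}(d)\geq0$.
Since $\Phi_n$ is monic in $d$, we have $v_{\mathfrak p}(\Phi_n(s_i,d))<0$ when $v_{\mathfrak p}(d)<0$.
Thus $\Phi_n(s_i,d)$ is never a unit at $\mathfrak p$. \hfill $\Box$

\begin{prop} \label{faltings}
For any finite set $T\subset k^\times$ there are $m,n\geq1$ such that $\Theta_{m,n}\cap T=\emptyset$.
\end{prop}
{\em Proof.} Write $a\in T$ as $\lambda+\lambda^{-1}$. Then $U_j(a)=0$ if and only if $\lambda^2\neq1$ and
$\lambda^{2j}=1$. In that case $\lambda^2$ has order at least 3, because $a\neq0$.
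Choose $m\geq3$ congruent to 1 modulo all the orders that arise in this way. Then $U_m(a)U_{m+1}(a)\neq0$ for all $a\in T$.

For $a\in T$ consider the curve in the $(s,e)$-plane
$$C_a\colon\quad U_m(s)U_{m+1}(s)R(s,e)=a-s.$$
Its equation has degree 6 in $e$, with leading coefficient $s^2U_m(s)U_{m+1}(s)$ and constant term $\pm(s-a)$.
These are coprime, so $C_a$ contains no line $s={\rm const}$.
Let $\theta$ be one of the $2m-2$ non-zero roots of $U_mU_{m+1}$. It is a simple root, and $\theta\neq a$.
At a point above $\theta$ of the smooth projective model of $C_a$, the function $e$ has a pole and
${\rm ord}(s-\theta)=-6\,{\rm ord}(e)$. So the degree 6 projection to the $s$-line is totally ramified over $\theta$.
Hence $C_a$ is geometrically irreducible, and its genus $\gamma$ satisfies
$$2\gamma-2\geq-12+5(2m-2)>0.$$
By Faltings's theorem \cite{Fal}, the set $C_a(k)$ is finite.

Choose $n$ by applying Lemma \ref{padic} to the points $(s,e)\in\bigcup_{a\in T}C_a(k)$ with $e\neq0$.
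If some $a\in T$ were exceptional, then $(s,\Phi_n(s,d))$ would be one of these points for some $s,d\in k$.
This contradicts the choice of $n$. \hfill $\Box$

\begin{prop} \label{sparse}
Assume the $abc$ inequality over $k$, and let $n\geq9$ be divisible by $3$. Then $\Theta_{n,n}$ has
$O(X^{4[k:\Q]/(n-6)})$ elements of height at most $X$.
\end{prop}
{\em Proof.} Let $a=s+\Psi(s,d)$ have height at most $X$, where $\Phi_n(s,d)\neq0$.

Suppose that $\Psi(s,d)\neq0$. The polynomial $\Psi$ is divisible by $U_n(s)U_n(d+2)$, and
$h(\Psi(s,d))\leq h(a)+h(s)+\log2$. Lemma \ref{abc} gives
$$(n-6)\max\{h(s),h(d)\}\leq \log X+O(1).$$
So there are $O(X^{4[k:\Q]/(n-6)})$ possible pairs $(s,d)$.

Suppose that $\Psi(s,d)=0$, so that $a=s$. Either $s$ is one of the finitely many roots of $sU_nU_{n+1}$, or
$\Phi_n(s,d)=s^2-4+\iota$ with $\iota\in\{0,1\}$. Putting $V(d)=d\,U_n(d+2)^2$, we rewrite the last equation as
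$$(s^2-4)(V(d)+1)=dV(d)-\iota.$$
A common root of $V(d)+1$ and $dV(d)-\iota$ would have to be $d=-\iota$. But $V(0)=0$, and $V(-1)=0$ because 3 divides $n$.
So these polynomials are coprime, and $s^2$ is a rational function of $d$ of degree $2n$.
Hence $h(d)\leq n^{-1}\log X+O(1)$, and the pair $(d,\iota)$ determines $s$ up to sign.
This leaves $O(X^{2[k:\Q]/n})$ values of $a$. \hfill $\Box$

\section{Word equations}

\subsection{Main theorem}

Let $S$ be a $k$-scheme of finite type with smooth locus $S^\sm$, and let $K\supset k$ be a field.
Two points of $S(K)$ are {\em $\A^1$-equivalent} if they are joined by a chain of morphisms $\A^1_K\to S$.
Suppose that we are given a morphism $\pi\colon S\to\A^l_k$ and a reduced closed subscheme $Y\subset\A^l_k$.
We say that $Y$ {\em lifts locally} to $S$ if there are an open covering $Y=\bigcup V_j$ and
morphisms $\sigma_j\colon V_j\to S^\sm$ such that

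(a) $\pi\circ\sigma_j$ is the inclusion of $V_j$ into $\A^l_k$;

(b) for every field $K\supset k$ and every $y\in(V_i\cap V_j)(K)$, the points $\sigma_i(y)$ and $\sigma_j(y)$ are
$\A^1$-equivalent in $S^\sm$.

\noindent In this case $Y(K)\subset\pi(S(K))$ for all $K$. Condition (b) is needed only for Corollary \ref{BM}.

Both of our main results are deduced from the following statement.

\begin{theo} \label{main}
Fix $m,n\geq1$. Let $\sY\subset\A^1_\Q\times\A^l_\Q$ be a closed subscheme, and for $a\in k$ let
$\sY_a\subset\A^l_k$ be its reduced fibre over $a$. From the equations of $\sY$ one can compute a word
$w\in\sF_r$ and a conjugation invariant morphism $\pi\colon\SL(2)^r\to\A^l$ with the following properties.

{\rm (i)} Both $I$ and $-I$ are values of $w$ on $\SL(2)(k)$.

{\rm (ii)} If $\alpha\in\SL(2)(k)$ is non-central with trace $a$, then $\sY_a$ lifts locally to $S_{w,\alpha}$.

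{\rm (iii)} If, moreover, $a\notin\Theta_{m,n}$, then $\pi(S_{w,\alpha}(k))=\sY_a(k)$.
\end{theo}
{\em Proof.} We shall apply Proposition \ref{one}. We use letters $p,q,t$, one letter $u_i$ for each coordinate $y_i$ introduced
below, and some further letters $b_{\gamma,\iota}$. The {\em standard values} of the letters are
\begin{equation}
p=E(1),\quad q=E'(-1),\quad t={\rm diag}(2,1/2),\quad u_i=E(y_i). \label{std}
\end{equation}
For these values $\nu=pqp$ equals $N(1)$, so $\nu u_i\nu^{-1}=E'(-y_i)$.

\smallskip

{\em The word $w_0$.} Let $y_0,y_1,\ldots,y_l$ be the coordinates on $\A^1\times\A^l$, and let $L$ be as in Lemma \ref{product}.
For each $j=1,\ldots,2L$ introduce four new coordinates, with letters $u,u',u'',u'''$ say, and put
$c_j=u\,(\nu u'\nu^{-1})\,u''\,(\nu u'''\nu^{-1})$. The standard value of $c_j$ can be any element of $\SL(2)(k)$. Define
$$w_0=\prod_{i=1}^L\big(c_{2i-1}\,\omega(p,q)\,c_{2i-1}^{-1}\big)\big(c_{2i}\,\omega(p,q)^{-1}c_{2i}^{-1}\big).$$
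The trace of the standard value of $w_0$ is a polynomial $\tau$ in the new coordinates, with integer coefficients.
Changing the signs of the values of the letters does not change the value of $w_0$.

\smallskip

{\em The words $\rho_i$.} Add the equation $y_0=\tau$ to the equations of $\sY$.
We have $2yy'=(y+y')^2-y^2-y'^2$. So, after introducing further coordinates that are polynomial functions of the previous ones,
we obtain an equivalent system $(*)$ in which each equation has one of the forms
$$y_i=1,\qquad y_i+y_j=y_{j'},\qquad y_i^2=y_j.$$
For each equation $\gamma$ of the third form and each $\iota\in\{0,1\}$ take a new letter $b=b_{\gamma,\iota}$.
Let $R_{\gamma,\iota}$ be the set of three words
$$b^2,\qquad b\,q\,b^{-1}(u_ju_i^{2\iota}p^\iota)^{-1},\qquad (b\,u_ip^\iota)^3.$$
The list $\rho_1,\ldots,\rho_e$ consists of the following words:

(1) $tpt^{-1}p^{-4}$, $pqp(qpq)^{-1}$, and $[u_i,p]$ for all $i$;

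(2) $u_ip^{-1}$ for each equation $y_i=1$, and $u_iu_ju_{j'}^{-1}$ for each equation $y_i+y_j=y_{j'}$;

(3) $[\rho,z\rho'z^{-1}]$ for all $\gamma$, all $\rho\in R_{\gamma,0}$, $\rho'\in R_{\gamma,1}$, and all $z\in\sZ$.

\noindent Let $w$ be the word given by Proposition \ref{one}. Define $\pi$ by
$$\pi_i=\big(2-\tr(u_i^2q^2)\big)/4,\qquad i=1,\ldots,l.$$
If $q$ and $u_i$ have their standard values up to sign, then $\pi_i=y_i$.

\smallskip

{\em Proof of} (i). By Lemma \ref{product} the word $w_0$ takes the values $\pm I$. Now use Proposition \ref{one} (i).

\smallskip

{\em Proof of} (ii). Choose $C_1,\ldots,C_{2L}$ for $\alpha$ as in Lemma \ref{product}, and fix the coordinates occurring
in $c_j$ so that its standard value is $C_j$. Then $w_0=\alpha$ and $\tau=a$.
All the coordinates $y_i$ become regular functions on $\sY_a$, and they satisfy $(*)$.

For a family $\mu=(\mu_\gamma)$ of elements of $\{0,1\}$, let $V_\mu\subset\sY_a$ be the open set where
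$y_i+\mu_\gamma\neq0$ for every equation $\gamma\colon y_i^2=y_j$. These sets cover $\sY_a$.
Over $V_\mu$ take the standard values (\ref{std}) and put $b_{\gamma,\mu_\gamma}=N(y_i+\mu_\gamma)$.
Give arbitrary values to the remaining letters $b_{\gamma,1-\mu_\gamma}$, which we call free.
The words in (1) and (2) equal $I$. The identities
\begin{equation}
N(y)^2=-I,\qquad N(y)E'(-1)N(y)^{-1}=E(y^2),\qquad (N(y)E(y))^3=I \label{N}
\end{equation}
show that the words in $R_{\gamma,\mu_\gamma}$ are central, so the words in (3) equal $I$ too.
By Proposition \ref{one} (ii), applied over field extensions of $k$, every point obtained in this way lies in $S_{w,\alpha}$,
and $\tr(w)$ has the same differential there as $\tr(w_0)$.

This differential is non-zero: vary the first letter of $c_{2L-1}$ and use Lemma \ref{product}.
Since $w$ commutes with conjugation, the image of its differential contains the tangent space to the conjugacy class of $\alpha$.
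That tangent space is the kernel of the differential of the trace at $\alpha$. So $w$ is smooth at all our points,
and they lie in $S_{w,\alpha}^\sm$.

Define $\sigma_\mu\colon V_\mu\to S_{w,\alpha}^\sm$ by setting the free letters equal to $I$. Condition (a) is clear.
For $y\in\sY_a(K)$ let $\xi(y)$ be the point with the standard values (\ref{std}), with
$b_{\gamma,\iota}=N(y_i+\iota)$ if $y_i+\iota\neq0$, and with $b_{\gamma,\iota}=I$ otherwise.
If $y\in V_\mu(K)$, then $\sigma_\mu(y)$ and $\xi(y)$ differ only in the free letters. Any element of $\SL(2)(K)$ is a product
of elementary matrices, so it is joined to $I$ by a morphism $\A^1_K\to\SL(2)$.
Hence $\sigma_\mu(y)$ is $\A^1$-equivalent to $\xi(y)$ in $S_{w,\alpha}^\sm$, which gives (b).

\smallskip

{\em Proof of} (iii). In view of (ii) it remains to show that $\pi$ maps $S_{w,\alpha}(k)$ to $\sY_a(k)$.
Fix a $k$-point of $S_{w,\alpha}$. By Proposition \ref{one} (iii) we have $w_0=\alpha$, so $\omega(p,q)\neq I$.
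By Lemma \ref{dense} the group $\langle p,q\rangle$ is Zariski dense. Applying Proposition \ref{one} (iii) again,
we see that all the words in (1), (2), (3) are central.

Since $tpt^{-1}=\pm p^4$, an eigenvalue $\lambda$ of $p$ satisfies $\lambda^4=\pm\lambda^{\pm1}$, whence $\lambda^{30}=1$.
As $p^{120}\neq I$, the matrix $p$ is not semisimple. Neither is $q=\pm(pq)p(pq)^{-1}$.
Their eigenlines are defined over $k$, and they are distinct by density. After conjugating our point by an element of $\GL(2)(k)$,
which changes neither $\pi$ nor $\tr(w_0)$, we may assume that $p=\pm E(1)$ and $q=\pm E'(c)$.
The relation $pqp=\pm qpq$ reads
$$\begin{pmatrix}1+c&2+c\\c&1+c\end{pmatrix}=\pm\begin{pmatrix}1+c&1\\c(2+c)&1+c\end{pmatrix},$$
and gives $c=-1$. Next, $u_ipu_i^{-1}=\pm p$, where the sign is $+$ because $\tr(p)\neq0$.
Hence $u_i=\pm E(y_i)$ for some $y_i\in k$. By (2), the $y_i$ satisfy the linear equations of $(*)$.

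Let $\gamma$ be an equation $y_i^2=y_j$ of $(*)$. Suppose that $\rho\in R_{\gamma,0}$ and $\rho'\in R_{\gamma,1}$ are both non-central.
The polynomial $(d+4)\Phi_n$ vanishes at $d=0$ and at $d=-4$. So Lemma \ref{test} gives $z\in\sZ$ such that
$[\rho,z\rho'z^{-1}]$ has trace different from $\pm2$, contrary to (3).
Therefore, for some $\iota$, all three words in $R_{\gamma,\iota}$ are central. For $b=b_{\gamma,\iota}$ we then have
$$bqb^{-1}=\pm E(y_j+2\iota y_i+\iota).$$
Thus $b$ sends the second coordinate axis to the first. In particular $b$ is non-central, so $b^2=\pm I$ implies $\tr(b)=0$.
Hence $b=N(\beta)$ for some $\beta\in k^\times$, and $\beta^2=y_j+2\iota y_i+\iota$ by (\ref{N}).
The matrix $N(\beta)E(y_i+\iota)$ is non-central and has central cube, so its trace $-(y_i+\iota)/\beta$ equals $\pm1$.
Thus $\beta^2=(y_i+\iota)^2$, and $y_j=y_i^2$.

We have shown that the $y_i$ satisfy $(*)$. In particular $y_0=\tau=\tr(w_0)=a$, and the image
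$(y_1,\ldots,y_l)$ of our point under $\pi$ lies in $\sY_a(k)$. \hfill $\Box$

\begin{theo} \label{fibres}
Let $k$ be a number field and let $\alpha\in\SL(2)(k)$, $\alpha\neq I$. There is an algorithm which, given
a reduced closed subscheme $Y\subset\A^l_\Q$, produces a word $w$ and a morphism
$\pi\colon S_{w,\alpha}\to\A^l_k$ such that $Y_k$ lifts locally to $S_{w,\alpha}$ and
$$\pi\big(S_{w,\alpha}(k)\big)=Y(k).$$
\end{theo}
{\em Proof.} Let $a=\tr(\alpha)$. If $\alpha$ is non-central and $a\neq0$, fix $m,n$ with $a\notin\Theta_{m,n}$, using Proposition \ref{faltings}.
Then apply Theorem \ref{main} to $\sY=\A^1\times Y$.

Let $a=0$. Put $G(x,y)=x^2\,x'x^{16}x'^{-1}$, where $x'=yxy^{-1}$. In the notation of Lemma \ref{traces}, the condition $\tr(G(A,B))=0$ reads
\begin{equation}
U_2(s)U_{16}(s)\,d(d+4-s^2)=\tr(A^{18}), \label{zero}
\end{equation}
where the right side is a polynomial in $s$. At a root of $U_{16}$ we have $A^{16}=\pm I$, so the right side equals $\pm(s^2-2)$.
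Hence the curve (\ref{zero}) consists of finitely many lines $s={\rm const}$ and a double cover of the $s$-line, which is
ramified over the 12 roots of $U_{16}$ other than $0$ and $\pm\sqrt2$. By Faltings's theorem, the set $T$ of $s$-coordinates
of the $k$-points of (\ref{zero}) is finite. It does not contain 0. Fix $m,n$ with $\Theta_{m,n}\cap T=\emptyset$, let
$w_1$ and $\pi$ be given by Theorem \ref{main} for $\A^1\times Y$, and put $w=G(w_1,y)$ with a new letter $y$.

At a $k$-point of $S_{w,\alpha}$ the matrix $w_1$ is non-central, since otherwise $w=I$, and its trace lies in $T$.
So $\pi$ maps this point to $Y(k)$. Conversely,
$$\tr\big(G(E(1),E'(c))\big)=2-32c^4$$
has a simple zero at $c=1/2$. After conjugation we may assume that $\alpha=G(E(1),E'(1/2))$. Then
$S_{w_1,E(1)}\times\{E'(1/2)\}$ is contained in $S_{w,\alpha}$. The differential of $\tr(w)$ vanishes nowhere on this subscheme,
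so it lies in $S^\sm_{w,\alpha}$. Thus $Y_k$ lifts locally to $S_{w,\alpha}$.

Finally, for $\alpha=-I$ take the square of the word $w$ just constructed. Since $w^2+I=\tr(w)w$,
the scheme $S_{w^2,-I}$ is the hypersurface $\tr(w)=0$. All elements of $\SL(2)(k)$ of trace zero are conjugate
under $\GL(2)(k)$, so both claims follow from the previous paragraph. \hfill $\Box$

\medskip

The choice of $n$ relies on Faltings's theorem, and we do not claim that it is effective. It is made once for the pair $(k,\alpha)$
and does not depend on $Y$.

\subsection{Solubility and the Hasse principle}

An affine variety $Y$ over a number field $k$ can be regarded as an affine variety $Y_0$ over $\Q$.
Concretely, one replaces a primitive element of $k$ in the equations of $Y$ by a new variable, and adds its minimal polynomial to the equations.
Then $Y$ is open and closed in $Y_0\times_\Q k$, and $Y_0(k)$ is the disjoint union of the sets of $k$-points of the conjugates of $Y$
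under $\Aut(k)$. In particular, $Y_0(k)=\emptyset$ if and only if $Y(k)=\emptyset$.

\begin{cor} \label{H10}
Let $k$ be a number field and let $\alpha\in\SL(2)(k)$, $\alpha\neq I$. The problem of deciding whether a given word
takes the value $\alpha$ on $\SL(2)(k)$ is many-one equivalent to Hilbert's tenth problem over $k$.
\end{cor}
{\em Proof.} The equations of $S_{w,\alpha}$ are computable from $w$. In the other direction, apply Theorem \ref{fibres} to $Y_0$.
\hfill $\Box$

\medskip

Recall that an adelic point of a $k$-variety $S$ belongs to $S({\bf A}_k)^{\et,\Br}$ if, for every torsor $\T\to S$ under a finite
$k$-group, it lifts to a point of the Brauer--Manin set of some twist of $\T$, see \cite{Po}.

\begin{lem} \label{glue}
Let $Y$ be a smooth integral variety over a number field $k$, with generic point $\eta$.
Let $Y=\bigcup V_j$ be a finite covering by non-empty open sets, and let $\sigma_j\colon V_j\to S$ be morphisms to a $k$-variety $S$
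such that the points $\sigma_j(\eta)\in S(k(Y))$ are $\A^1$-equivalent.
If $Y({\bf A}_k)^{\et,\Br}\neq\emptyset$, then $S({\bf A}_k)^{\et,\Br}\neq\emptyset$.
\end{lem}
{\em Proof.} Let $(y_v)\in Y({\bf A}_k)^{\et,\Br}$. Spreading out the covering, we can choose indices $j(v)$ such that $y_v\in V_{j(v)}(k_v)$ for all $v$,
and such that $y_v$ is an integral point of $V_{j(v)}$ for almost all $v$. Then the points $x_v=\sigma_{j(v)}(y_v)$ form an adelic point of $S$.

Let $\T\to S$ be a torsor under a finite $k$-group, and let $\T_\eta$ be its pullback along $\sigma_1(\eta)$.
In characteristic zero, any such torsor over the affine line is constant. So for each $j$ we obtain an equivariant morphism
$\tau_j\colon\T_\eta\to\T$ above $\sigma_j(\eta)$, and any two of these are joined by a chain of equivariant morphisms $\T_\eta\times\A^1\to\T$.
The morphism $\tau_j$ identifies $\T_\eta$ with the generic fibre of $\sigma_j^*\T$.
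Hence the normalisation $\T'$ of $Y$ in $\T_\eta$ restricts to $\sigma_j^*\T$ over $V_j$.
Thus $\T'\to Y$ is a torsor, and $\tau_j$ extends to a morphism $\T'|_{V_j}\to\T$.

After twisting all these data by one cocycle, we can assume that $(y_v)$ lifts to a point $(t_v)\in\T'({\bf A}_k)^\Br$.
Let $\beta\in\Br(\T)$. We have $\Br(\A^1_K)=\Br(K)$ for every field $K$ of characteristic zero, so the classes $\tau_j^*\beta$ have the
same restriction to $\T_\eta$. As $\T'$ is smooth, they are the restrictions of one class $\beta'\in\Br(\T')$, see \cite[\S\S 3.5, 3.7]{CTS}.
Therefore
$$\sum_v{\rm inv}_v\,\beta\big(\tau_{j(v)}(t_v)\big)=\sum_v{\rm inv}_v\,\beta'(t_v)=0.$$
So $(\tau_{j(v)}(t_v))$ is a lifting of $(x_v)$ to $\T({\bf A}_k)^\Br$. \hfill $\Box$

\begin{cor} \label{BM}
Let $k$ be a number field and let $\alpha\in\SL(2)(k)$, $\alpha\neq I$. There is a word $w$ such that $S_{w,\alpha}(k)=\emptyset$,
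although $S_{w,\alpha}$ has a smooth, geometrically integral open subscheme $S$ with $S({\bf A}_k)^{\et,\Br}\neq\emptyset$.
\end{cor}
{\em Proof.} Poonen \cite{Po} constructed a smooth, projective, geometrically integral $k$-variety $W$ with $W(k)=\emptyset$ and
$W({\bf A}_k)^{\et,\Br}\neq\emptyset$. By \cite[Lemme 1.5]{Jou} there is an affine variety $Y$ which is a Zariski locally trivial
bundle of affine spaces over $W$. Clearly $Y(k)=\emptyset$. Lemma \ref{glue}, applied to local sections of $Y\to W$,
gives $Y({\bf A}_k)^{\et,\Br}\neq\emptyset$.

Let $w$ be the word attached to $Y_0$ by Theorem \ref{fibres}. Then $S_{w,\alpha}(k)=\emptyset$. Restrict the local sections to
$Y\subset Y_0\times_\Q k$. By condition (b) their images lie in one connected component $S$ of $S_{w,\alpha}^\sm$.
This component is geometrically connected, because it receives a morphism from a geometrically integral variety.
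We conclude by applying Lemma \ref{glue} once more. \hfill $\Box$

\subsection{Images of word maps}

Let $k$ be a number field. A subset of $k^N$ is {\em Diophantine} if it is a projection of the set of $k$-points of an affine $k$-variety.
We call a subset of $\SL(2)(k)\subset k^4$ {\em invariant} if it is stable under conjugation by $\GL(2)(k)$ and under $\Aut(k)$.

\begin{theo} \label{images}
Let $k$ be a number field, let $m,n\geq1$, and put $\Theta=\Theta_{m,n}\cup\{\pm2\}$.

{\rm (i)} Let $\Sigma\subset\SL(2)(k)$ contain all matrices with trace in $\Theta$.
Then $\Sigma$ is the image of a word map on $\SL(2)(k)$ if and only if it is invariant and Diophantine.

{\rm (ii)} The integers $m,n$ can be chosen so that $\Theta$ avoids any given finite subset of $k\setminus\{0,\pm2\}$.

{\rm (iii)} Assume the $abc$ inequality over $k$. For any $\varepsilon>0$ the integers $m,n$ can be chosen so that
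$\Theta$ has $O(X^\varepsilon)$ elements of height at most $X$.
\end{theo}
{\em Proof.} (i) The image of a word map is clearly invariant and Diophantine. Conversely, let $\Sigma$ have these properties, and put $D=\tr(\Sigma)$.
As $\Sigma$ is invariant and contains all matrices of trace $\pm2$, we have $\Sigma=\tr^{-1}(D)$. The set $D$ is the projection to the first coordinate of $Y(k)$,
for some affine $k$-variety $Y$. Let $\sY=Y_0$. The projection of $\sY(k)$ is the union of the conjugates of $D$ under $\Aut(k)$, which is $D$.
Thus $\sY_a(k)\neq\emptyset$ if and only if $a\in D$.

Let $w$ be the word attached to $\sY$ by Theorem \ref{main}. By parts (i) and (ii) of that theorem, every element of $\Sigma$ is a value of $w$.
If $\alpha\notin\Sigma$, then $a=\tr(\alpha)$ lies outside $D\supset\Theta$. So $\alpha$ is non-central, $a\notin\Theta_{m,n}$, and $\sY_a(k)=\emptyset$.
By Theorem \ref{main} (iii), $\alpha$ is not a value of $w$.

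Parts (ii) and (iii) are Propositions \ref{faltings} and \ref{sparse}. \hfill $\Box$

\medskip

The set $\Theta$ is itself Diophantine and stable under $\Aut(k)$. So every invariant Diophantine subset of $\SL(2)(k)$
becomes the image of a word map once the matrices with trace in $\Theta$ are added to it.

\begin{cor} \label{re}
Assume that the $abc$ inequality holds over $k$ and that $\Z$ is Diophantine in $k$. Then in Theorem {\rm\ref{images}} one can replace
`Diophantine' by `recursively enumerable', and there is a word whose set of values on $\SL(2)(k)$ is not recursive.
\end{cor}
{\em Proof.} The first claim follows from the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Mat}, on writing elements of $k$ in a basis over $\Q$.
For the second, take $\varepsilon<1$ in Theorem \ref{images} (iii), so that $\Z\setminus\Theta$ is infinite.
If $\Theta$ is not recursive, let $D=\Theta$. Otherwise let $D$ be the union of $\Theta$ and a recursively enumerable, non-recursive subset of $\Z\setminus\Theta$.
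In both cases $\tr^{-1}(D)$ is the image of a word map and is not recursive. \hfill $\Box$

\begin{rem}\label{sharp}{\rm
For every non-trivial word $w$ there is a $c>0$ such that, for large $X$, the values of $w$ on $\SL(2)(k)$ have at least $X^c$ distinct traces of height at most $X$.
Indeed, $\tr(w)$ is non-constant by Borel's theorem \cite{Bor}. Write each letter as a product of four elementary matrices and restrict to a
suitable line in the space of their entries. Then $\tr(w)$ becomes a non-constant polynomial in one variable, which we evaluate at integers.
So a set whose traces are sparser than every power of $X$ is never the image of a non-trivial word map.
}\end{rem}

\subsection{Complements}

The number of letters in Theorem \ref{fibres} grows with $Y$. For words in two letters, which are the subject of \cite{BKS},
the same tools give explicit counterexamples to the Hasse principle. For $m,n\geq1$ put
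$$w_{m,n}(x,y)=\big[x^m,\,[x,[x,y]^n]^2\big].$$

\begin{prop} \label{two}
Let $k$ be a number field and let $\alpha\in\SL(2)(k)$ have trace $a\neq\pm2$.

{\rm (i)} For all $m,n$ the equation $w_{m,n}=\alpha$ is soluble over every completion of $k$.

{\rm (ii)} There is an $n$ such that $w_{6,n}=\alpha$ is not soluble over $k$.

{\rm (iii)} Assume the $abc$ inequality over $k$, and let $n\geq6$. The equation $w_{n,n}=\alpha$ is soluble over $k$ for only
$O(X^{4[k:\Q]/(n-5)})$ traces $a$ of height at most $X$.
\end{prop}
{\em Proof.} By Lemma \ref{traces} we have $\tr(w_{m,n}(A,B))=2+F(s,d)$, where
$$F(s,d)=U_m(s)^2\,\Phi_2\big(s,\Phi_n(s,d)\big).$$

(i) Substitute $d=z/\big(4n^2(s^2-4)^2U_m(s)^2\big)$. Then $F$ becomes a polynomial in $z$ whose coefficients are rational functions of $s$.
They are regular at $s=\infty$, and there the polynomial equals $z$. By the implicit function theorem, the equation $F(s,d)=a-2$ has a solution $d\in k_v$
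for every $s\in k_v$ of sufficiently large absolute value. Take $s=\lambda+\lambda^{-1}$ with $\lambda\in k_v$ large, and put
$$A={\rm diag}(\lambda,\lambda^{-1}),\qquad B=E'(1)\,E\big(d/(4-s^2)\big).$$
Then $\delta(A,B)=d$. So $w_{m,n}(A,B)$ has trace $a$, and it is conjugate to $\alpha$ under $\GL(2)(k_v)$.

(ii) Consider the curve $U_6(s)^2\Phi_2(s,e)=a-2$. Each of its geometric components dominates the $s$-line, with degree $\ell$ say.
At a point above one of the five roots $\theta$ of $U_6$ we have $2\,{\rm ord}(s-\theta)=-4\,{\rm ord}(e)$, so the ramification index is even.
Hence the genus $\gamma$ of the component satisfies $2\gamma-2\geq-2\ell+5\ell/2>0$.
By Faltings's theorem the curve has finitely many $k$-points, and $e\neq0$ at each of them. Now choose $n$ by Lemma \ref{padic}.

(iii) For $m=n$ the polynomial $F$ is divisible by $U_n(s)U_n(d+2)$. If $F(s,d)=a-2$, then Lemma \ref{abc} gives
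$(n-5)\max\{h(s),h(d)\}\leq h(a)+O(1)$. It remains to count the pairs $(s,d)$. \hfill $\Box$

\end{document}
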